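\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{othertheorem}{Theorem}
\renewcommand{\theothertheorem}{\Alph{othertheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\str}{\mathrm{str}}

\title[The $k$-point function of maps]{The $k$-point function of maps of any genus, and a formula for the four-point function of planar maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $k$-point function counts maps with $k$ marked vertices whose mutual distances are all prescribed. Exact results were so far limited to $k\leq 3$. We show that for every $k$, in every genus, for arbitrary face weights and in the presence of spins, it is a rational function of the ordinary series of maps with boundaries, and we compute it by a finite recursion.

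In the planar case we obtain the three-point function for arbitrary face weights, and a determinantal formula for the four-point function at every metric that is not a tree metric. We deduce an exact formula for four points of the Brownian sphere. We also prove that non-crossing distances along the boundary of a large Boltzmann quadrangulation converge jointly to the Euclidean distances of a five-dimensional Brownian bridge.
\end{abstract}

\maketitle

\section{Introduction.}

Maps, or graphs embedded in orientable surfaces, can be studied as metric spaces thanks to Schaeffer's bijection and its extension to positive genus (\cite{CMS}). These bijections record the distances to \emph{one} vertex. This is enough to describe the profile of a large quadrangulation, in the plane (\cite{CS}) and, through Chapuy's opening of unicellular maps (\cite{Ch}), in any genus. The whole metric is now known to converge to a Brownian surface (\cite{LG13,Mi13,BM22}). The law of such a space is determined by the \emph{mutual} distances of $k$ random points, for all $k$. The corresponding enumerative object is the \emph{$k$-point function}, the series of maps with $k$ vertices at prescribed mutual distances.

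The planar two-point function was found by Bouttier, Di Francesco and Guitter (\cite{BDG}), and explained by continued fractions in \cite{BG12}. Bouttier and Guitter computed the three-point function of planar quadrangulations (\cite{BG08}) from Miermont's bijection (\cite{Mi09}), and a few related models followed (\cite{FG,AB}). That method has $k$ parameters for $\binom k2$ distances. To our knowledge no $k$-point function with $k\geq4$ has been obtained, even for planar quadrangulations. The related problem of prescribing all the distances along the boundary of a planar map was recently solved by Budd for one special family of face weights (\cite{Budd}).

In this paper we treat both problems for all $k$, all genera and all face weights, and we allow the vertices to carry spins, as in the Ising model. The answer is a rational function of the series of maps with boundaries, in whose definition distances play no role (Theorem~\ref{thm:main}). In particular every $k$-point function of bipartite quadrangulations of genus $g$, with weight $t$ per face, is a rational function of $\sqrt{1-12t}$. The case $k=1$ is the rationality theorem of Bender and Canfield (\cite{BC}). We cut maps along leftmost geodesics, a tool that we take from \cite{BG12}. The point of the proof is that any shortcut between boundary vertices simplifies the map, and that only \emph{one} boundary metric has no shortcut, so that its series is obtained by subtraction.

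For planar maps and $k\leq 4$ the computation can be made explicit. With $k=3$, or with $k=4$ outside tree metrics, we obtain
$$
G(D)=\Delta_1\cdots\Delta_k\,\frac{Q(D)^2}{H_{D_{12}}H_{D_{23}}\cdots H_{D_{k1}}}.
$$
Here the $\Delta_i$ are finite differences and the $H_n$ are the squared norms of a family of orthogonal polynomials. The series $Q$ is a linearization coefficient of this family if $k=3$, and a ratio of explicit determinants if $k=4$ (Theorems~\ref{thm:four} and~\ref{thm:det}).

These determinants grow quickly with the distances, and we do not obtain the scaling limit of the full four-point function. We do obtain a five-parameter family of its marginals in closed form (Theorem~\ref{thm:sphere}). We also identify the limit law of any non-crossing family of boundary distances with that of a Brownian bridge in $\mathbb R^5$ (Theorem~\ref{thm:five}). For distances from a single point this is Le Gall's Bessel bridge (\cite{LG22}).

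{\bf Organization of the paper:} Section~\ref{sec:maps} defines the objects and the slicing operation; Section~\ref{sec:key} turns slicing into an equation, which is solved in Section~\ref{sec:rec}; Sections~\ref{sec:poly} and~\ref{sec:four} contain the explicit planar formulas, and Section~\ref{sec:limits} their scaling limits.

\section{Maps.}\label{sec:maps}

\subsection{Definitions}

Maps are connected and orientable, and may have loops and multiple edges. We write $\dist$ for the graph distance; a corner stands for its vertex.

Fix a finite graph $\mathsf H$, possibly with loops, whose vertices are called \emph{spins}. Each vertex of a map carries a spin, and adjacent vertices carry adjacent spins. A single loop $\mathsf H$ gives plain maps, a single edge gives bipartite maps, and complete graphs with loops give the Ising and Potts models.

\begin{definition}
A \emph{piece} is a map with $r\geq1$ numbered faces called \emph{holes}, each rooted at a corner, and $k\geq0$ numbered \emph{marks} placed on vertices. Its \emph{sites} are its marks and the corners of its holes. Its \emph{weight} is the product of a variable $y_s$ for each vertex of spin $s$, and of a variable $t_w$ for each face other than a hole, where $w$ is the cyclic word of spins around that face. A \emph{disc} is a piece of genus $0$ with one hole.
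\end{definition}

Holes need not be simple or disjoint, and marks may coincide. The \emph{series} of a set of pieces is the sum of their weights. It is a power series in the $t_w$, and its \emph{constant term} is its value when all the $t_w$ vanish. We let $F_g(w_1,\dots,w_r)$ be the series of unmarked pieces of genus $g$ whose holes carry the words $w_1,\dots,w_r$.

A \emph{side} is a portion of the contour of a hole. It is \emph{geodesic} if its length is the distance between its ends, and \emph{strict} if it is the only geodesic between them.

\subsection{Slicing along a path}

We apply the slicing and gluing of vertices of \cite{Ch} along a whole path. Let $c$ be a corner of a hole of a piece $\m$, let $c'$ be another site, and let $\gamma=(\gamma_0,\dots,\gamma_n)$ be a simple path from $c$ to $c'$, with $n\geq 0$. To \emph{slice} $\m$ along $\gamma$, double each edge of $\gamma$, and split each $\gamma_i$ into a left copy $\lambda_i$ and a right copy $\rho_i$. The splitting passes between the doubled edges and through the corners $c$ and $c'$. If $c'$ is a mark, $\gamma_n$ is not split, and the mark is replaced by the corner at the tip of the slit. Other marks lying on $\gamma$ go to the left.

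The slit becomes part of the holes, and is bordered by two sides $\lambda$ and $\rho$, the \emph{banks}. The result $\bar\m$ is either one piece, or two pieces with one bank each. The second case occurs only if $c$ and $c'$ belong to the same hole. The new holes are numbered and rooted by any fixed rule. We have:
\begin{itemize}
\item[(S)] the vertices of the banks are pairwise distinct, except that $\lambda_n=\rho_n$ if $c'$ is a mark; $\lambda_i$ and $\rho_i$ have the same spin; no mark lies on $\rho\setminus\lambda$.
\end{itemize}
Conversely, if two sides in the same position satisfy (S), we can glue each $\lambda_i$ to $\rho_i$ through their corners and collapse the resulting faces of degree $2$. This is the inverse operation. The weight of $\m$ is that of $\bar\m$ divided by the product $y(\rho)$ of the weights of the vertices of $\rho\setminus\lambda$.

The \emph{complexity} of a piece of genus $g$ is $\kappa=2g+r+k-1$. It vanishes only for unmarked discs. By Euler's formula, either $\bar\m$ is connected and has complexity $\kappa-1$, or the complexities of its two components add up to $\kappa$. In both cases the value of $g+r$ in a component is at most its value in $\m$.

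\section{Leftmost geodesics: the key lemma.}\label{sec:key}

\subsection{The type of a piece}

Fix an integer $L\geq 0$.

\begin{definition}
The \emph{type} of a piece consists of its genus, the degrees of its holes, the spins of its sites, and the distances between its sites, every distance larger than $L$ being replaced by $\infty$. A type is \emph{anchored} if each mark is at distance at most $L$ from a hole. We let $Z(\theta)$ be the series of pieces of type $\theta$. When a side is specified, $Z^{\str}(\theta)$ is the series of those in which that side is strict.
\end{definition}

\begin{lemma}\label{lem:type}
The type of $\m$ is determined by the types of the components of $\bar\m$ and the position of the banks. If $\m$ is anchored, so are these components.
\end{lemma}
\begin{proof}
Cut a path between two sites of $\m$ at its visits to $\gamma$. Each portion lifts to a path between sites of $\bar\m$, and conversely paths of $\bar\m$ project to $\m$. So a distance in $\m$ is a minimum of sums of distances between sites of $\bar\m$, in which one may jump between $\lambda_i$ and $\rho_i$. A sum which is at most $L$ has all its terms at most $L$. For the second statement, follow a geodesic from a mark to a hole, and stop if it meets $\gamma$.
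\end{proof}

\subsection{The key lemma}

The \emph{leftmost geodesic} from $c$ to $c'$ takes at each step the leftmost edge that gets closer to $c'$. Edges are ordered from the corner $c$ at the first step, and from the edge of arrival afterwards.

\begin{lemma}\label{lem:key}
The path $\gamma$ is the leftmost geodesic from $c$ to $c'$ if and only if:
\begin{itemize}
\item[i.] $\dist(c,c')=n$ in $\m$;
\item[ii.] $\lambda$ is strict in $\bar\m$;
\item[iii.] if $c'$ is a corner, $\dist(\lambda_0,\rho_n)>n$ in $\bar\m$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume i. If $\gamma$ is not leftmost, some geodesic follows $\gamma$ up to $\gamma_i$ and leaves it on the left. We may assume that it follows $\gamma$ again from its first return. It then lifts to a path of length $n$ in $\bar\m$, other than $\lambda$, from $\lambda_0$ to $\lambda_n$ or $\rho_n$. So ii or iii fails.

Conversely, such a path projects to a geodesic of $\m$. Its first edge outside $\lambda$ starts from some $\lambda_i$ with $i<n$, hence lies on the left of $\gamma$.
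\end{proof}

Suppose that $\dist(c,c')=n\leq L$ in the type $\theta$. By Lemma~\ref{lem:type}, conditions (S), i and iii can be read from the types of the components of $\bar\m$. Slicing along the leftmost geodesic therefore gives
\begin{equation}\label{eq:key}
Z(\theta)=\sum_{\theta'}\frac{Z^{\str}(\theta')}{y(\rho)}+\sum_{\theta',\theta''}\frac{Z^{\str}(\theta')\,Z(\theta'')}{y(\rho)} .
\end{equation}
The two sums correspond to one and two components, and the strict side is $\lambda$. They run over the finitely many types that satisfy (S) and iii and whose gluing has type $\theta$.

\section{The $k$-point function in any genus.}\label{sec:rec}

\subsection{The recursion}

Let $\mathcal R_g$ be the ring of quotients $A/B$, where $A$ and $B$ are polynomials over $\mathbb Z$ in the $y_s^{\pm1}$ and the series $F_h(w_1,\dots,w_r)$ with $h+r\leq g+1$, and $B$ has constant term $1$. Thus $\mathcal R_0$ involves only discs.

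\begin{proposition}\label{prop:rec}
Let $\theta$ be an anchored type of genus $h$ with $r$ holes, where $h+r\leq g+1$. Then $Z(\theta)\in\mathcal R_g$, and $Z^{\str}(\theta)\in\mathcal R_g$ for every side of length at most $L$.
\end{proposition}
\begin{proof}
Slicing preserves the hypotheses. Let $p$ be the total degree of the holes. We argue by induction on $(\kappa,p)$ in lexicographic order, and at each level we treat all the series $Z$ before the series $Z^{\str}$.

\smallskip\noindent{\bf step 1: the series $Z$.}
Call $\theta$ \emph{reducible} if it has a corner $c$ and a site $c'$ at distance $n\leq L$ such that $c'$ is a mark, or $c'$ belongs to another hole, or $c'$ belongs to the same hole and $n$ is smaller than both arcs between $c$ and $c'$.

In that case apply \eqref{eq:key} to $(c,c')$. A component has complexity smaller than $\kappa$, unless there is a second component which is an unmarked disc. The first component then contains all the other holes, and one of the two arcs has been replaced in it by a shorter bank. Its total degree is thus smaller than $p$. So $Z(\theta)\in\mathcal R_g$ by induction.

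An anchored type that is not reducible has no marks. Its distances are $\infty$ between different holes, and on each hole they are those of the cycle, truncated at $L$. There is therefore only one such type for a given genus and given words $w_1,\dots,w_r$. Its series is $F_h(w_1,\dots,w_r)$ minus the series of the reducible types with the same data, which have just been treated.

\smallskip\noindent{\bf step 2: the series $Z^{\str}$.}
Fix the genus, the degrees of the holes, the number of marks, and a side $s$ of length $n\leq L$. If $n=0$ then $Z^{\str}=Z$, so let $n\geq 1$. Let $\Theta$ be the finite set of anchored types with these data in which $s$ is geodesic. For the other types $Z^{\str}=0$.

Let $s$ run from $c$ to $c'$ with the hole on its right, and apply \eqref{eq:key} to $(c,c')$ for each $\theta\in\Theta$. After slicing, $s$ and $\rho$ bound a hole of degree $2n$, while $\lambda$ takes the place of $s$ next to the complementary arc. That arc has length at least $n$. So in a term with two components, the component of $\rho$ has level at most $(\kappa,p)$, and its series $Z(\theta'')$ is known by induction or by step 1.

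The component of $\lambda$ has complexity smaller than $\kappa$, except when the component of $\rho$ is a separate unmarked disc. In that case its type belongs to $\Theta$. Hence
\begin{equation}\label{eq:system}
\sum_{\theta'\in\Theta}M(\theta,\theta')\,Z^{\str}(\theta')\in\mathcal R_g\qquad(\theta\in\Theta).
\end{equation}
Here $M(\theta,\theta')\in\mathcal R_g$ counts, with the factor $1/y(\rho)$, the discs with two geodesic sides $\rho$ and $s$ whose gluing turns $\theta'$ into $\theta$. If such a disc has no face other than its hole, it is a tree with $n$ edges containing a geodesic of length $n$. It is then a path, of weight $y(\rho)$, and gluing it changes nothing. So the constant term of $M$ is the identity matrix, and Cramer's rule solves \eqref{eq:system} in $\mathcal R_g$.
\end{proof}

\begin{definition}
Let $D$ be a $k\times k$ matrix of nonnegative integers. The \emph{$k$-point function} $W_g(D)$ is the series of rooted maps of genus $g$, with root vertex $v_1$ and marked vertices $v_2,\dots,v_k$, such that $\dist(v_i,v_j)=D_{ij}$ for all $i,j$. All faces are weighted.
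\end{definition}

\begin{theorem}\label{thm:main}
For all $g$, $k$ and $D$, the series $W_g(D)$ belongs to $\mathcal R_g$. So does the series of pieces of genus $g$ with one hole of given degree, $k$ marks, and prescribed distances between all their sites. In both cases an expression is given by a finite recursion.
\end{theorem}
\begin{proof}
Take $L$ larger than the prescribed distances. The second series is a finite sum of series $Z(\theta)$ with $\theta$ anchored. For the first, double the root edge. This is a bijection between rooted maps and pieces with one hole of degree $2$, other than a single edge, and it preserves weights and distances. Finally, the induction above is well founded, and each step calls finitely many others.
\end{proof}

\subsection{Enumerative corollaries}

Since denominators have constant term $1$, the weights may be specialized.

\begin{corollary}
For all $g$, $k$ and $D$, the $k$-point function of bipartite quadrangulations of genus $g$, with weight $t$ per face, is a rational function of $\sqrt{1-12t}$. Every $k$-point function of planar triangulations carrying an Ising model on their vertices is algebraic.
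\end{corollary}
\begin{proof}
Give weight $p_j$ to faces of degree $2j$, and let $z=1+\sum_j\binom{2j-1}{j}p_jz^j$. By \cite{CF}, the series of bipartite maps of given genus with one hole of given degree is a rational function of $z$ and of finitely many sums $\sum_jc_jp_jz^j$ with $c_j\in\mathbb Q$. Further holes are created by differentiating in the $p_j$. Setting $p_2=t$ and the other $p_j$ to zero, we find that all the $F_h$ lie in $\mathbb Q(z)=\mathbb Q(\sqrt{1-12t})$.

The series of planar Ising triangulations with a simple boundary is algebraic for every boundary word (\cite{AMS}). Splitting a disc at the multiple points of its boundary shows that every $F_0(w)$ is algebraic.
\end{proof}

\section{The planar case: geodesic polygons and orthogonal polynomials.}\label{sec:poly}

From now on maps are planar and have no spins. Vertices have weight $1$ and faces of degree $j$ have weight $t_j$. Let $F_n$ be the series of unmarked discs of degree $n$, where $F_0=1$ counts the one-vertex map. Define a linear form on polynomials by $\langle x^n\rangle=F_n$.

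\subsection{Non-crossing distances}

A \emph{polygon} is a disc whose contour is divided into sides, possibly of length $0$. It is unmarked unless otherwise stated. A \emph{bigon} is a polygon with two sides, and it is \emph{geodesic} if both are. Let $H_n$ be the series of geodesic bigons with sides of length $n$. Let $A_{m,n}$ be the series of bigons with one side of length $m$ and one strict side of length $n$. We have $A_{n,n}=1$, and $A_{m,n}=0$ for $m<n$. So there are unique monic polynomials $P_n$ such that
$$x^m=\sum_nA_{m,n}P_n(x).$$

Slicing a disc between two corners always disconnects it, and gluing two discs along geodesic sides does not change the distances inside either of them. By Lemma~\ref{lem:key}, a disc with two corners at distance $n$ is thus the same as a pair of discs, one with a strict side and one with a geodesic side, both of length $n$. Exchanging the two corners, we may choose which part receives the strict side. If the corners coincide, one part is the one-vertex map.

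We use this in two ways. Consider a class of polygons defined by conditions on the distances between corners that are not interior to a given side $s$. Let $Z(m)$ be its series when $s$ has length $m$. Let $Z^{\mathrm{geo}}(n)$ and $Z^{\str}(n)$ be its series when $s$ has length $n$ and is geodesic, or strict. Slicing between the ends of $s$ with each of the two choices gives
\begin{equation}\label{eq:two}
Z(m)=\sum_nA_{m,n}Z^{\mathrm{geo}}(n),\qquad Z^{\mathrm{geo}}(n)=H_n\,Z^{\str}(n).
\end{equation}

\begin{proposition}\label{prop:poly}
The series of polygons with geodesic sides of lengths $n_1,n_2,\dots$ and other sides of prescribed lengths summing to $m$ is $\langle x^mP_{n_1}P_{n_2}\cdots\rangle$. In particular $\langle P_nP_{n'}\rangle=H_n\mathbf 1_{n=n'}$.

Place the corners of a hole on a circle, and draw non-crossing chords $\delta$ between them, possibly with common or equal ends. The series of discs in which the ends of each chord $\delta$ are at distance $n_\delta$ is
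\begin{equation}\label{eq:product}
\prod_\delta\frac1{H_{n_\delta}}\ \prod_{\text{cells }K}\Big\langle x^{m(K)}\prod_{\delta\text{ bounding }K}P_{n_\delta}\Big\rangle ,
\end{equation}
where $m(K)$ is the number of contour edges along the cell $K$.
\end{proposition}
\begin{proof}
By the first identity in \eqref{eq:two}, requiring a side of length $n$ to be geodesic replaces $x^n$ by $P_n$. We apply this to one side at a time. By the second identity, slicing along a chord expresses the series as the product of two series with a geodesic side, divided by $H_{n_\delta}$. Induction on the number of chords gives \eqref{eq:product}.
\end{proof}

Being orthogonal, the $P_n$ satisfy $xP_n=P_{n+1}+S_nP_n+R_nP_{n-1}$, and $H_n=R_1\cdots R_n$. The series $R_n$ and $S_n$ are the coefficients of the continued fraction of $\sum F_nz^n$. They are computed in \cite{BG12}, where they are identified with the two-point function. We write $C_{abc}=\langle P_aP_bP_c\rangle$.

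\subsection{The denominators}

\begin{corollary}\label{cor:laurent}
For planar maps without spins, the series of Theorem~\ref{thm:main} are polynomials with integer coefficients in the $S_n$ and the $R_n^{\pm1}$. These polynomials do not depend on the face weights.
\end{corollary}
\begin{proof}
Each $F_m$ is a polynomial in the $R_n$ and $S_n$. It is thus enough to prove that the determinant of $M$ in \eqref{eq:system} is a product of series $H_n$.

Glue a geodesic bigon with sides $\rho,s$ on the side $\lambda$, and let $b_{ij}\geq|i-j|$ be the distance from $\rho_i$ to $s_j$ in the bigon. Distances between sites that are not interior to the side are unchanged. For such a site $z$,
$$\dist(z,s_j)=\min_i\big(\dist(z,\lambda_i)+b_{ij}\big)\geq\dist(z,\lambda_j).$$
So $M$ is triangular for the entrywise order on types.

Let $J$ be the set of indices $0<j<n$ for which some $z$ has $\dist(z,\lambda_j)\leq L$ and $\dist(z,\lambda_j)\leq\dist(z,\lambda_{j\pm1})$. For these $j$ and $z$, every term with $i\neq j$ exceeds $\dist(z,\lambda_j)$. So the type is preserved only if $b_{jj}=0$ for all $j\in J$. This condition is also sufficient: if $\dist(z,\lambda_j)\leq L$, one can move along $\lambda$ from $j$ to $J\cup\{0,n\}$, getting closer to $z$ at each step. The diagonal entry of $M$ thus counts geodesic bigons pinched at the positions of $J$, and is a product of series $H_n$.
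\end{proof}

\section{The three-point and four-point functions.}\label{sec:four}

\subsection{Statement of the formula}

Let $k\in\{3,4\}$, and let $D$ be a symmetric integer matrix with zero diagonal, indexed modulo $k$. For $k=4$ we assume throughout that
\begin{equation}\label{eq:generic}
D_{13}+D_{24}>\max(D_{12}+D_{34},\ D_{23}+D_{41}).
\end{equation}
Up to relabelling, a metric on four points satisfies \eqref{eq:generic} unless it is a tree metric, that is, unless the two largest of these three sums are equal. For tree metrics we only have the recursion of Theorem~\ref{thm:main}.

We consider maps and polygons whose marks and distinguished corners, called \emph{terminals}, carry labels in $\{1,\dots,k\}$. Such an object is \emph{admissible} if each of its sides joins two labels $j,j+1$ and has length $D_{j,j+1}$, and if any two terminals with labels $i,j$ are at distance at least $D_{ij}$.

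Let $G(D)$ be the series of admissible unrooted planar maps with marks $1,\dots,k$ such that $\dist(i,i+1)=D_{i,i+1}$ for all $i$. For $k=3$ this is the three-point function. For $k=4$, taking differences in $D_{13}$ and $D_{24}$ prescribes all six distances. Let $Q(D)$ be the series of admissible polygons with corners $1,\dots,k$. For $k=3$ we have $Q(D)=C_{D_{12}D_{23}D_{31}}$.

Let $T_iD$ be obtained by subtracting $1$ from the off-diagonal entries of row and column $i$. This preserves \eqref{eq:generic}. Set $\Delta_iX(D)=X(D)-X(T_iD)$, terms in which some $D_{j,j+1}$ is negative being zero.

\begin{theorem}\label{thm:four}
If all the $D_{i,i+1}$ are positive, then for arbitrary face weights
$$
G(D)=\Delta_1\cdots\Delta_k\,\frac{Q(D)^2}{H_{D_{12}}H_{D_{23}}\cdots H_{D_{k1}}}.
$$
\end{theorem}

We need two lemmas. The first says that gluing creates no forbidden shortcut. It is suggested by the tight span of a four-point metric (\cite{Dress}).

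\begin{lemma}\label{lem:glue}
Assume that $D$ satisfies the triangle inequalities. Gluing sides with the same labels, in one or several admissible polygons, gives an admissible object.
\end{lemma}
\begin{proof}
Fix $i$. On each polygon set $h(v)=\max_z(D_{i,m(z)}-\dist(z,v))$, where $z$ runs over its terminals and $m(z)$ is the label of $z$. This function is $1$-Lipschitz. By admissibility and the triangle inequality, $h(z)=D_{i,m(z)}$.

Let $v$ be at position $s$ on a side of length $\ell=D_{j,j+1}$ running from $j$ to $j+1$. We claim that
\begin{equation}\label{eq:V}
h(v)=\max(D_{ij}-s,\ D_{i,j+1}-\ell+s).
\end{equation}
The two ends of the side give the lower bound. For a terminal $z$ with label $m$, we have $\dist(z,v)\geq D_{mj}-s$ and $\dist(z,v)\geq D_{m,j+1}-\ell+s$. So the upper bound follows from
$$D_{im}+D_{j,j+1}\leq\max(D_{mj}+D_{i,j+1},\ D_{m,j+1}+D_{ij}).$$
This holds by \eqref{eq:generic} if the four labels are distinct. Otherwise it is trivial or a triangle inequality.

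By \eqref{eq:V}, $h$ takes the same values on sides that are glued together. It thus defines a $1$-Lipschitz function on the glued object, equal to $0$ at terminals labelled $i$ and to $D_{im}$ at terminals labelled $m$.
\end{proof}

The second lemma replaces the leftmost geodesic when there is no corner to start from. Consider a geodesic bigon with sides $\lambda,\rho$ from $u$ to $v$, the hole being on the right of $\lambda$. Let it carry a vertex $w$ lying on no geodesic from $u$ to $v$. Call such a geodesic \emph{near} if $w$ does not lie between it and $\lambda$. Call the bigon \emph{reduced} if $\lambda$ is its only near geodesic.

\begin{lemma}\label{lem:first}
Let $u\neq v$ be vertices of a planar map, and let $w$ lie on no geodesic between them. There is exactly one geodesic from $u$ to $v$ along which slitting the map gives a reduced bigon. Moreover, each bigon as above is obtained in a unique way by gluing a geodesic bigon on the side $\lambda$ of a reduced one.
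\end{lemma}
\begin{proof}
We use the lattice structure of planar flows (\cite{KNK}). A geodesic from $u$ to $v$ is the same as an integer unit flow from $u$ to $v$ that only uses edges in a direction where $\dist(u,\cdot)$ increases. For a function $\phi$ on faces and an oriented edge $\epsilon$, let $\partial\phi(\epsilon)$ be the value on the right of $\epsilon$ minus the value on its left. Given a geodesic $\gamma$, every geodesic is $\gamma+\partial\phi$ for a unique integer function $\phi$ vanishing around $w$. The constraints on $\phi$ are bounds on its differences across edges, so their solutions are stable under maximum and minimum. Hence there is a greatest geodesic.

If $\gamma+\partial\phi$ is a geodesic with $\phi\geq0$, so is $\gamma+\partial\min(\phi,1)$. Thus $\gamma$ is the greatest geodesic if and only if no nonempty set $X$ of faces avoiding $w$ makes $\gamma+\partial\mathbf 1_X$ a geodesic. Now slit along $\gamma$. The flow $\lambda+\partial\mathbf 1_X$ is always nonnegative on the banks, the flow $\gamma+\partial\mathbf 1_X$ is always nonnegative on $\gamma$, and they agree elsewhere. So one is a geodesic if and only if the other is. The geodesics $\lambda+\partial\mathbf 1_X$ with $X$ avoiding $w$ are exactly the near ones, which proves the first statement.

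In a bigon, the sets $X$ that give near geodesics are stable under union. Slicing along a near geodesic leaves a reduced bigon around $w$ if and only if its set $X$ is the largest one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
For $2\leq j\leq k$, let $\mathcal D_j(D)$ be the set of admissible polygons with corners labelled $1,2,\dots,j-1,j,j-1,\dots,2$ in this order, with marks $j+1,\dots,k$, and such that
\begin{equation}\label{eq:exact}
\dist(i,i+1)=D_{i,i+1}\qquad(j\leq i\leq k).
\end{equation}
Let $Z_j(D)$ be its series, and let $\mathcal D_1(D)$ be the set counted by $G(D)$. We begin with three remarks.

(a) If one of these sets is nonempty, or if $Q(D)\neq0$, then $D$ satisfies the triangle inequalities. This is clear for $k=3$. For $k=4$ it is clear for the upper bounds on $D_{13}$ and $D_{24}$. The other inequalities follow from these and \eqref{eq:generic}, as in $D_{13}>D_{12}+D_{34}-D_{24}\geq D_{12}-D_{23}$.

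(b) Let $k=4$. In an admissible object, a path of length $D_{j,j+1}$ from $j$ to $j+1$ and a path of length $D_{j+2,j+3}$ from $j+2$ to $j+3$ are disjoint. Otherwise, exchanging their halves would contradict \eqref{eq:generic}.

(c) For $j<k$, slice along a path $\gamma$ of length $D_{j,j+1}$ from $j$ to $j+1$. Then the conditions defining $\mathcal D_j$ hold before slicing if and only if those defining $\mathcal D_{j+1}$ hold after it. Indeed, slicing can only increase distances. It does not change the distances from an unsplit end of the geodesic $\gamma$, since a geodesic from that end can be rerouted along $\gamma$ up to its last visit to $\gamma$. The only other equality in \eqref{eq:exact} has $k=4$ and $i=j+2$, and it persists by (b). Conversely, gluing can only decrease distances, and it preserves admissibility by (a) and Lemma~\ref{lem:glue}.

\smallskip\noindent{\bf step 1: opening the sphere.}
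For $k=3$ we relabel so that $D_{12}<D_{23}+D_{31}$; this is preserved by $T_1$ and $T_2$. In both cases the mark $w=3$ lies on no geodesic from $1$ to $2$. For $k=4$, by (b), the mark $4$ is joined to $w$ by a path that avoids all these geodesics. By the second statement of Lemma~\ref{lem:first}, the reduced elements of $\mathcal D_2(D)$ therefore have series $Z_2(D)/H_{D_{12}}$. By its first statement and (c), $G(D)$ counts those whose two sides meet only at their ends.

If the sides of a reduced bigon meet at an inner vertex, the bigon splits in two there, and the part that does not contain $w$ is a path. So this happens exactly when one of the corners $1,2$ is at a leaf. Deleting a leaf at corner $i$ is a bijection onto the reduced elements of $\mathcal D_2(T_iD)$. By inclusion and exclusion,
$$G=\Delta_1\Delta_2\,(Z_2/H_{D_{12}}).$$

\smallskip\noindent{\bf step 2: reaching the other marks.}
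Let $2\leq j<k$ and $n=D_{j,j+1}$. In $\mathcal D_{j+1}(D)$, let $\lambda$ and $\rho$ be the two sides from $j$ to $j+1$, the hole being on the right of $\lambda$. The elements in which $\lambda$ is strict have series $Z_{j+1}/H_n$, as in \eqref{eq:two}. Indeed, a remaining mark $4$ is joined to corner $1$ by a path that avoids all geodesics between the ends of $\lambda$, by (b). So it is never in the bigon that is sliced off, nor on $\rho$.

By Lemma~\ref{lem:key} and (c), $Z_j$ counts the elements in which $\lambda$ is strict and meets $\rho$ only at the tip. If $\lambda$ is strict and meets $\rho$ earlier, the two sides coincide from that vertex on, and the tip is a leaf. Deleting it is a bijection onto the elements of $\mathcal D_{j+1}(T_{j+1}D)$ in which $\lambda$ is strict. Hence
$$Z_j=\Delta_{j+1}\,(Z_{j+1}/H_{D_{j,j+1}}).$$

\smallskip\noindent{\bf step 3: closing the cycle.}
Slice an element of $\mathcal D_k(D)$ along the leftmost geodesic from $k$ to $1$. We get two admissible polygons with opposite orientations, one of which has a strict side. By Lemma~\ref{lem:glue} every such pair arises. So $Z_k=Q^2/H_{D_{k1}}$ by \eqref{eq:two}.

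The theorem follows, since $\Delta_{j+1}$ does not act on $D_{12},\dots,D_{j-1,j}$.
\end{proof}

\subsection{Quadrilaterals with two constrained diagonals}

It remains to compute $Q$ for $k=4$. Write $(a,b,c,d;e,f)$ for $(D_{12},D_{23},D_{34},D_{41};D_{13},D_{24})$. Replacing a negative $e$ or $f$ by $0$ does not change $Q$, so we assume $e,f\geq0$.

A \emph{profile} of length $|\sigma|=m$ is a sequence $\sigma=(\sigma_0,\dots,\sigma_m)$ in $\{0,\dots,f\}$ with $|\sigma_{i+1}-\sigma_i|\leq1$. Let $\Omega(\sigma,\tau)$ be the series of bigons with sides $(l_0,\dots,l_{|\sigma|})$ and $(r_0,\dots,r_{|\tau|})$, starting from the same corner, such that
$$\psi(i,j):=\sigma_i+\dist(l_i,r_j)+\tau_j\geq f\quad\text{for all }i,j.$$

\begin{lemma}\label{lem:Omega}
One has
$$
\Omega(\sigma,\tau)=\sum_{h\geq0}(-1)^h\sum_{(i_1,j_1)<\dots<(i_h,j_h)}\ \sum_{n_1,\dots,n_h}\ \prod_{s=0}^{h}\frac{\langle x^{m_{s+1}-m_s}P_{n_s}P_{n_{s+1}}\rangle}{H_{n_s}} .
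$$
The chains are taken in $\{0,\dots,|\sigma|\}\times\{0,\dots,|\tau|\}$ with the product order. For $1\leq s\leq h$ we set $m_s=i_s+j_s$ and sum over $0\leq n_s<f-\sigma_{i_s}-\tau_{j_s}$. At the ends, $m_0=n_0=n_{h+1}=0$ and $m_{h+1}=|\sigma|+|\tau|$.
\end{lemma}
\begin{proof}
A chain is a family of non-crossing chords. By \eqref{eq:product}, the right side counts each bigon with the coefficient $\sum(-1)^h$, summed over the chains of $V=\{\psi<f\}$. This is $1$ if $V$ is empty.

Otherwise let $z_0$ minimize $\psi$. Geodesics with interlaced ends meet, so $\psi(z\vee z_0)+\psi(z\wedge z_0)\leq\psi(z)+\psi(z_0)$. Hence $\psi(z\vee z_0)\leq\psi(z)$, and $z\mapsto z\vee z_0$ is an order-preserving map of $V$ to itself with $z\leq z\vee z_0\geq z_0$. The complex of chains of a poset with such a map is contractible (\cite[\S1.5]{Qu}). The coefficient is therefore $0$.
\end{proof}

Let $\sigma^{m,m'}$ be the profile of length $m+m'$ given by $\sigma_i=\min(f,|i-m|)$. Extend $\Omega$ bilinearly to formal combinations of profiles, and set
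$$\xi_{a,b}=\sum_{m,m'}\big([x^m]P_a\big)\big([x^{m'}]P_b\big)\,\sigma^{m,m'}.$$

\begin{theorem}\label{thm:det}
Let $I$ be the set of profiles of length smaller than $e$. Then
$$
Q(a,b,c,d;e,f)=\frac1{\det\Omega(I,I)}\,
\det\begin{pmatrix}\Omega(I,I)&\Omega(I,\xi_{d,c})\\ \Omega(\xi_{a,b},I)&\Omega(\xi_{a,b},\xi_{d,c})\end{pmatrix}.
$$
\end{theorem}
\begin{proof}
Let $U(\sigma,\pi)$ be the series of bigons with sides of lengths $|\sigma|$ and $|\pi|$, the second one strict, such that $\pi_j=\min(f,\min_i(\sigma_i+\dist(l_i,r_j)))$ for all $j$. Let $\Omega'(\pi,\tau)$ be the part of $\Omega(\pi,\tau)$ in which the first side is geodesic. Slice a bigon between its ends. Every path from one side to the other meets the cut. So the bigons whose ends are at distance $n$ contribute $\sum_{|\pi|=n}U(\sigma,\pi)\Omega'(\pi,\tau)$ to $\Omega(\sigma,\tau)$. In particular
\begin{equation}\label{eq:LU}
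\Omega(\sigma,\tau)=U(\sigma,I)\,\Omega'(I,\tau)\quad\text{if }\sigma\in I\text{ or }\tau\in I.
\end{equation}

The matrices $U(I,I)$ and $\Omega'(I,I)$ are block triangular with respect to length. The diagonal blocks of $U$ are identities. Those of $\Omega'$ have constant term $\mathbf 1_{\pi\geq f-\tau}$, which is unitriangular after the permutation $\tau\mapsto f-\tau$. So both matrices are invertible, and \eqref{eq:LU} gives, for all $\sigma$ and $\tau$,
$$\Omega(\sigma,I)\,\Omega(I,I)^{-1}\,\Omega(I,\tau)=U(\sigma,I)\,\Omega'(I,\tau).$$
The Schur complement $\Omega(\sigma,\tau)-\Omega(\sigma,I)\Omega(I,I)^{-1}\Omega(I,\tau)$ is thus the part of $\Omega(\sigma,\tau)$ in which the ends are at distance at least $e$.

For $\sigma=\sigma^{m_1,m_2}$ and $\tau=\sigma^{m_4,m_3}$, it counts the quadrilaterals with sides of lengths $m_1,\dots,m_4$ such that $\dist(1,3)\geq e$ and $\dist(2,4)\geq f$. The first identity in \eqref{eq:two} makes the four sides geodesic, and replaces $\sigma$ and $\tau$ by $\xi_{a,b}$ and $\xi_{d,c}$.
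\end{proof}

In one case no determinant is needed. In a quadrilateral with geodesic sides the diagonals meet, so $\dist(1,3)+\dist(2,4)\geq S:=\max(a+c,b+d)$. Suppose that the maps are bipartite, that $e\equiv a+b\equiv c+d \pmod 2$, and that $e+f=S+2$, where $e$ and $f$ may have any sign. By parity, the events $\dist(1,3)<e$ and $\dist(2,4)<f$ are then disjoint. So \eqref{eq:product} gives
\begin{equation}\label{eq:closed}
Q=\sum_{n\geq e}\frac{C_{abn}C_{cdn}}{H_n}-\sum_{n<f}\frac{C_{bcn}C_{dan}}{H_n}.
\end{equation}
For example $G(1,1,1,1;2,2)=(R_2/R_1-1)^2$. For quadrangulations this is $t^2+12t^3+\cdots$, in agreement with a direct count.

\section{Scaling limits for quadrangulations.}\label{sec:limits}

We now take $t_4=t$ and all other weights zero. Define $R$ and $q$ by $R=1+3tR^2$ and $q+q^{-1}+1=1/(tR^2)$, and let $[n]=(1-q^n)/(1-q)$.

\begin{othertheorem}[\cite{BDG,BG12}]
For quadrangulations, $S_n=0$ and $R_n=R\,\frac{[n][n+3]}{[n+1][n+2]}$.
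\end{othertheorem}

This is the recurrence of the continuous $q$-ultraspherical polynomials of parameter $q^2$. Rogers' linearization formula (\cite[\S8.5]{GR}) gives, with $s=(a+b+c)/2$,
\begin{equation}\label{eq:rogers}
H_n=R^n\frac{[n+3]}{[3][n+1]},\qquad
C_{abc}=R^s\,\frac{[s+3]\,[s-a+1][s-b+1][s-c+1]}{[3]\,[a+1][b+1][c+1]}
\end{equation}
if $s-a$, $s-b$, $s-c$ are nonnegative integers, and $C_{abc}=0$ otherwise. With these values the case $k=3$ of Theorem~\ref{thm:four} is the formula of \cite{BG08}. Series of discs converge for $t\leq1/12$. In that range $0\leq q\leq 1$, so that
\begin{equation}\label{eq:bounds}
R^{-n}H_n\geq1/3,\qquad R^{-s}C_{abc}\leq s+3 .
\end{equation}

\subsection{Four points of the Brownian sphere}

By \cite{LG13,Mi13}, the mutual distances of four uniform vertices in a uniform planar quadrangulation with $n$ faces, divided by $n^{1/4}$, converge in law. Let $\mathbf d=(\mathbf d_{ij})$ be the limit. Fix $\Lambda>0$ and let $\alpha=\sqrt{3/2}\,\Lambda^{1/4}$. If $a,b,c$ are the sides of a triangle with half-perimeter $s$, set
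$$
Y(a,b,c)=\frac{\sinh\alpha s\,\sinh\alpha(s-a)\,\sinh\alpha(s-b)\,\sinh\alpha(s-c)}{\alpha\,\sinh\alpha a\,\sinh\alpha b\,\sinh\alpha c},
$$
and set $Y=0$ otherwise. With $f=\max(a+c,b+d)-e$, define
$$
\mathcal Q(a,b,c,d,e)=\int_{r>e}Y(a,b,r)Y(c,d,r)\,dr-\int_{r<f}Y(b,c,r)Y(d,a,r)\,dr .
$$

\begin{theorem}\label{thm:sphere}
Let $\varphi$ be smooth with compact support in $(0,\infty)^4\times\mathbb R$. Let $\Phi(\mathbf d)$ be the integral of $\varphi(\mathbf d_{12},\mathbf d_{23},\mathbf d_{34},\mathbf d_{41},e)$ over the values of $e$ for which $\mathbf d_{13}>e$ and $\mathbf d_{24}>f$. Then
$$
\int_0^\infty\sqrt v\,\exp(-\Lambda v)\,\mathbb E\big[\Phi(v^{1/4}\mathbf d)\big]\,dv=\frac{9\sqrt\pi}4\int\mathcal Q^2\ \partial_1\partial_2\partial_3\partial_4\varphi ,
$$
where $\partial_1=\partial_a+\partial_d+\partial_e$, $\partial_2=\partial_a+\partial_b$, $\partial_3=\partial_b+\partial_c+\partial_e$ and $\partial_4=\partial_c+\partial_d$.
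\end{theorem}
\begin{proof}
Take $12t=1-\Lambda N^{-4}$, so that $N\log q\to-2\alpha$ as $N\to\infty$. Multiply the identity of Theorem~\ref{thm:four}, at $D_{24}=S+2-e$, by $\varphi((a,b,c,d,e)/N)$. Sum over the lattice $e\equiv a+b\equiv c+d\pmod2$, which has index $4$ and is stable under the $T_i$.

By Tutte's formula, the number of quadrangulations with $n$ faces and four distinct marks is equivalent to $12^n\sqrt n/(2\sqrt\pi)$. For each of them, the sum over $e$ is $N/2$ times the value of $\Phi$ at its distances divided by $N$, up to a bounded error. The function $\Phi$ is bounded and continuous. Writing $n=vN^4$, we find that the left side divided by $N^7$ tends to $1/(4\sqrt\pi)$ times the first integral.

On the right side, use \eqref{eq:closed} and \eqref{eq:rogers}. The powers of $R$ cancel. Without them, $H_n\to1/3$ and $C/N\to Y/3$ when the indices are of order $N$. By \eqref{eq:bounds} and dominated convergence, $Q/N^3\to\mathcal Q/6$. So the quotient in Theorem~\ref{thm:four}, divided by $N^6$, tends boundedly to $\frac94\mathcal Q^2$. We sum by parts to move the $\Delta_i$ onto $\varphi$. The right side divided by $N^7$ then tends to $9/16$ times the second integral.
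\end{proof}

\subsection{Boundary distances and Brownian motion in dimension five}

Choose a disc of degree $2p$ at random, with probability proportional to its weight at $t=1/12$. Its scaling limit is the free Brownian disc (\cite{BM17}). For $u\in[0,1)$, let $v_p(u)$ be the vertex at the corner numbered $\lfloor2pu\rfloor$.

\begin{theorem}\label{thm:five}
Let $\{u_i,u_i'\}$ be finitely many non-crossing chords of the circle $[0,1)$, possibly with common ends. Let $B$ be a standard Brownian bridge in $\mathbb R^5$. When $p$ tends to infinity,
$$
\Big(\frac{\dist(v_p(u_i),v_p(u'_i))}{\sqrt{2p}}\Big)_i\longrightarrow\big(\|B_{u_i}-B_{u_i'}\|\big)_i\quad\text{in law.}
$$
\end{theorem}
\begin{proof}
Adding chords, we may assume that they are the $k\geq3$ sides and $k-3$ diagonals of a triangulated polygon inscribed in the circle. Let $\tau_1,\dots,\tau_k$ be the lengths of the arcs cut off by its sides. By \eqref{eq:product}, the probability of given distances is proportional to a product of three kinds of factors: $A_{m,n}$ for a side with distance $n$ that cuts off $m$ edges, $C_{abc}$ for a triangle, and $1/H_n$ for a diagonal. Each distance has a prescribed parity.

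At $t=1/12$ we have $q=1$. The recurrence $A_{m+1,n}=A_{m,n-1}+R_{n+1}A_{m,n+1}$ gives, with $j=(m-n)/2$,
$$A_{m,n}=R^j\binom mj\frac{(n+1)(n+2)}{(m-j+1)(m-j+2)}.$$
The total power of $R$ is constant, so we omit it. By \eqref{eq:rogers} and Heron's formula, $C_{abc}\sim\mathcal A^2/(3abc)$, where $\mathcal A$ is the area of the Euclidean triangle with sides $a,b,c$. Gaussian bounds on binomial coefficients and \eqref{eq:bounds} allow dominated convergence. The rescaled distances therefore converge to the law with density proportional to
\begin{equation}\label{eq:density}
\prod_{\text{sides }i}r_i^2\exp\Big(-\frac{r_i^2}{2\tau_i}\Big)\prod_{\text{triangles}}\frac{\mathcal A^2}{abc},
\end{equation}
where $r_i$ is the rescaled distance along the $i$-th side.

Up to translation, the values of $B$ at the $k$ vertices have a density proportional to the product of the same exponentials. Let us compute the image of Lebesgue measure, adding one vertex at a time. The first side contributes $r_1^4\,dr_1$. A new vertex at distances $a,b$ from the ends of a segment of length $c$ is at distance $h=2\mathcal A/c$ from its line. Up to a constant, it contributes
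$$h^3\,\frac{ab}{ch}\,da\,db=4\,\frac{\mathcal A^2}{abc}\,\frac{a^2b^2}{c^2}\,da\,db.$$
Each diagonal appears once as a new edge and once as a base, and the first side appears once as a base. The product is again \eqref{eq:density}.
\end{proof}

\section*{A concluding remark}

One should not expect a product formula for all the series of Corollary~\ref{cor:laurent}. Among the quadrangulated discs of degree $2p$ without shortcut, those with the fewest faces are the rhombus tilings of the $2p$-gon (see \cite{Co}), and no closed formula is known for their number. Two asymptotic questions remain open. One is the limit of the determinants of Theorem~\ref{thm:det}. The other is the behaviour at large distances of the series of Theorem~\ref{thm:main} for critical spins, which should contain the fractal dimension of these models.

\begin{thebibliography}{99}
\bibitem{AMS} M.~Albenque, L.~M\'enard, G.~Schaeffer, Local convergence of large random triangulations coupled with an Ising model, \emph{Trans. Amer. Math. Soc.} 374 (2021).
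\bibitem{AB} J.~Ambj\o rn, T.~Budd, Multi-point functions of weighted cubic maps, arXiv:1408.3040.
\bibitem{BC} E.~Bender, E.~R.~Canfield, The number of rooted maps on an orientable surface, \emph{J. Combin. Theory Ser. B} 53 (1991).
\bibitem{BM17} J.~Bettinelli, G.~Miermont, Compact Brownian surfaces I. Brownian disks, \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BM22} J.~Bettinelli, G.~Miermont, Compact Brownian surfaces II. Orientable surfaces, arXiv:2212.12511.
\bibitem{BDG} J.~Bouttier, P.~Di Francesco, E.~Guitter, Geodesic distance in planar graphs, \emph{Nuclear Phys. B} 663 (2003).
\bibitem{BG08} J.~Bouttier, E.~Guitter, The three-point function of planar quadrangulations, \emph{J. Stat. Mech.} (2008), arXiv:0805.2355.
\bibitem{BG12} J.~Bouttier, E.~Guitter, Planar maps and continued fractions, \emph{Comm. Math. Phys.} 309 (2012).
\bibitem{Budd} T.~Budd, Double-scaled SYK from boundary metrics of planar maps, arXiv:2607.01995.
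\bibitem{Ch} G.~Chapuy, The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees, \emph{Probab. Theory Related Fields} 147 (2010).
\bibitem{CF} G.~Chapuy, W.~Fang, Generating functions of bipartite maps on orientable surfaces, \emph{Electron. J. Combin.} 23 (2016).
\bibitem{CMS} G.~Chapuy, M.~Marcus, G.~Schaeffer, A bijection for rooted maps on orientable surfaces, \emph{SIAM J. Discrete Math.} 23 (2009).
\bibitem{CS} P.~Chassaing, G.~Schaeffer, Random planar lattices and integrated superBrownian excursion, \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{Co} M.~Cossarini, \emph{Discrete surfaces with length and area and minimal fillings of the circle}, PhD thesis, IMPA (2018).
\bibitem{Dress} A.~Dress, Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups, \emph{Adv. Math.} 53 (1984).
\bibitem{FG} \'E.~Fusy, E.~Guitter, The three-point function of general planar maps, \emph{J. Stat. Mech.} (2014), arXiv:1403.3514.
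\bibitem{GR} G.~Gasper, M.~Rahman, \emph{Basic hypergeometric series}, 2nd ed., Cambridge University Press (2004).
\bibitem{KNK} S.~Khuller, J.~Naor, P.~Klein, The lattice structure of flow in planar graphs, \emph{SIAM J. Discrete Math.} 6 (1993).
\bibitem{LG13} J.-F.~Le Gall, Uniqueness and universality of the Brownian map, \emph{Ann. Probab.} 41 (2013).
\bibitem{LG22} J.-F.~Le Gall, The Brownian disk viewed from a boundary point, arXiv:2006.11050.
\bibitem{Mi09} G.~Miermont, Tessellations of random maps of arbitrary genus, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).
\bibitem{Mi13} G.~Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, \emph{Acta Math.} 210 (2013).
\bibitem{Qu} D.~Quillen, Homotopy properties of the poset of nontrivial $p$-subgroups of a group, \emph{Adv. Math.} 28 (1978).
\end{thebibliography}

\end{document}
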